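\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Vol{\mathrm{Vol}}
\def\AVR{\mathrm{AVR}}
\def\dv{\,d\mathrm{vol}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}

\begin{document}

\title{Gap Theorem under non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20, 53C20, 53C21}
\keywords{gap Theorem, Ricci curvature, collapsing, almost flat manifold}

\begin{abstract}
We consider complete manifolds with non-negative Ricci curvature whose curvature has small scaling invariant $L^1$ average on every ball. No volume growth is assumed. We show that the universal cover has Euclidean volume growth, and that its volume deficit is bounded linearly by the average curvature at infinity. In particular, the manifold is flat if this average tends to zero along one sequence of balls. This extends gap Theorems of Chan-Lee, Hsiao-Lee and Deruelle-Lee-Schulze-Simon-Topping to $\Ric\geq0$ and removes their Dini condition. We also obtain a corresponding almost flat manifold Theorem.
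\end{abstract}

\maketitle

\section{Introduction}

On a Riemannian manifold $(M^n,g_0)$, the curvature seen from a point $x$ at scale $r$ is measured by the scaling invariant quantity
\begin{equation}
k(x,r):=r^2\fint_{B_{g_0}(x,r)}|\Rm(g_0)|\dv_{g_0}.
\end{equation}
A \textit{gap Theorem} says that a complete non-negatively curved manifold is flat once its curvature decays fast enough. For point-wise decay, such results go back to Mok-Siu-Yau \cite{MSY} and Greene-Wu \cite{GW}, see also \cite{ESS,Drees}. In the K\"ahler case with non-negative bisectional curvature, Ni \cite{Ni} found the optimal condition, namely $k(x_0,r)=o(1)$ as $r\to+\infty$ at one point.

In the Riemannian case, Chan-Lee \cite{CL1} proved that non-negative complex sectional curvature forces flatness if
\begin{equation}\label{eqn:dini}
\sup_{x\in M}\int_0^\infty k(x,r)\,\frac{dr}r\leq\e(n).
\end{equation}
Hsiao-Lee \cite{HL} reached the same conclusion for locally conformally flat metrics with $\Ric\geq0$ and $n\geq5$, continuing the work of Chen-Zhu \cite{CZ}. Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} did so for weakly PIC1 metrics with sectional curvature bounded from below. Each of these proofs runs a geometric flow which preserves the curvature condition. Under $\Ric\geq0$ alone, there are gap Theorems for small $L^{n/2}$ norm of curvature \cite{Cheeger,CL2,Martens}, but they assume Euclidean volume growth.

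To our knowledge, it has remained open whether $\Ric\geq0$ and \eqref{eqn:dini} imply flatness. We prove that they do. In fact the integral over all scales is not needed: smallness at each scale suffices, together with decay along one sequence of balls. Write $\AVR=\lim_{r\to\infty}\Vol(B(x,r))/(\omega_nr^n)$ for the asymptotic volume ratio.

\begin{thm}\label{thm:main}
For each $n\geq3$ there are $\e_0(n),C(n)>0$ with the following property. Let $(M^n,g_0)$ be a complete manifold such that
\begin{enumerate}
\item[(i)] $\Ric(g_0)\geq0$;
\item[(ii)] $k(x,r)\leq\e_0$ for all $x\in M$ and $r>0$.
\end{enumerate}
Then the universal cover $\widetilde M$ has Euclidean volume growth and is diffeomorphic to $\R^n$. Moreover, for every $x_0\in M$,
\begin{equation}\label{eqn:main}
1-\AVR(\widetilde M)\leq C\liminf_{r\to+\infty}k(x_0,r).
\end{equation}
In particular, if $k(x_0,r_i)\to0$ for some $x_0\in M$ and $r_i\to+\infty$, then $g_0$ is flat.
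\end{thm}

\begin{cor}\label{cor:dini}
For each $n\geq3$ there is $\e(n)>0$ such that every complete $n$-manifold with $\Ric\geq0$ satisfying \eqref{eqn:dini} is flat.
\end{cor}

The metrics in the three results above have $\Ric\geq0$ and $|\Rm|\leq C\mathcal R$, where $\mathcal R$ is the scalar curvature, so those results are special cases of Corollary~\ref{cor:dini}. Unlike \eqref{eqn:dini}, condition (ii) admits smoothed cones with a singular set of codimension two. The linear order in \eqref{eqn:main} is sharp, the $L^1$ average cannot be replaced by an $L^p$ average with $p<1$, and for $n\geq4$ the smallness in (ii) cannot be relaxed to boundedness, see Remark~\ref{rem:sharp}. Because of (ii), Theorem~\ref{thm:main} does not contain the gap Theorems which assume a stronger sign condition and decay at a single point, see \cite{Ni,CL1,CL3,CLL}.

The compact counterpart extends the Gromov-Ruh Theorem \cite{Gromov,Ruh}. It was proved in \cite{CL1} under a Dini condition and an almost PIC1 condition (almost non-negative sectional curvature if $n=3$).

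\begin{thm}\label{thm:almost-flat}
For each $n\geq3$ there is $\e_1(n)>0$ with the following property. If a closed manifold $(M^n,g_0)$ of diameter $D$ satisfies $\Ric(g_0)\geq-\e_1D^{-2}$ and $k(x,r)\leq\e_1$ for all $x\in M$ and $r\leq D$, then $M$ is diffeomorphic to an infranil manifold.
\end{thm}

We construct local Ricci flows with $|\Rm|\leq\a t^{-1}$ by the induction in time of Hochard \cite{Hochard} and Simon-Topping \cite{ST2}. The usual way of closing such an induction meets two obstacles. The Ricci lower bound is not preserved when $n\geq4$. Also, without a Dini condition, the quadratic term in the evolution of $|\Rm|$ gives an error which diverges logarithmically at $t=0$. We therefore use the hypotheses on $\Ric$ and $k$ only at time zero.

We lift the flow by the exponential map of a positive time, as in \cite{DLSST}; see \cite{HW} for an earlier use of local covers in Ricci flow smoothing. If $\a$ is small, the lifted initial metric has almost Euclidean volume at scale $\sqrt{t/\a}$. On such a ball, small $L^1$ curvature produces an almost parallel frame, which shows that the ball is as close to Euclidean as we wish. Finally we evolve coordinates on this ball by the heat equation and compare volumes. This improves the bound $\a t^{-1}$ to $Ce^{-c/\sqrt\a}\,t^{-1}$. The same frame gives \eqref{eqn:main} by a degree argument.

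Section 2 collects the results we quote. In section 3 we build the frame, and in section 4 we prove the local curvature estimate. In section 5 we construct the flow and prove the Theorems.

\section{Some preliminaries}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, which may change from line to line. We normalize $|\Rm|$ so that it bounds the sectional curvatures, and $|du|$ is the operator norm. The Euclidean ball of radius $r$ about $0$ is $\mathbb B(r)$. Along a Ricci flow $\partial_tg=-2\Ric$, we write $B_t$, $d_t$, $\Vol_t$ for balls, distance and volume of $g(t)$, and $\Box=\partial_t-\Delta_{g(t)}$. Manifolds and flows need not be complete.

\begin{lma}\label{lma:RF}
There is $\b(n)\geq1$ such that every Ricci flow on $M\times[0,1]$ with $|\Rm|\leq\a t^{-1}$, $\a\leq1$, has the following properties.
\begin{enumerate}
\item[(a)] If $B_0(x,r)\Subset M$, then $B_t(x,r-\b\sqrt{\a t})\subset B_s(x,r-\b\sqrt{\a s})$ for $0\leq s\leq t\leq1$.
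\item[(b)] If $B_0(x,r)\Subset M$, then $\rho=d_t(x,\cdot)+\b\sqrt t$ satisfies $\Box\rho\geq0$ in the barrier sense where $\b+1<\rho<r$.
\item[(c)] For $\eta>0$ there is $\Lambda_1(n,\eta)$ such that if $B_0(x,\Lambda_1)\Subset M$ and $\mathcal R(g(0))\geq-\Lambda_1^{-2}$ on this ball, then $\mathcal R(x,t)\geq-\eta$ for $t\in[0,1]$.
\end{enumerate}
\end{lma}
\begin{proof}
Part (a) is \cite[Corollary 3.3]{ST1} and (b) is \cite[Lemma 8.3]{Perelman}. Part (c) is a rescaling of \cite[Lemma 8.1]{ST1}, which goes back to \cite{Chen}.
\end{proof}

The next Lemma combines the conformal completion of Hochard \cite[Corollaire IV.1.2]{Hochard} with Shi's existence Theorem \cite{Shi}, see \cite[Proposition 4.2]{LT}. It needs no bound on the injectivity radius.

\begin{lma}\label{lma:Hochard}
There is $A(n)\geq1$ such that if $(U,h)$ satisfies $|\Rm(h)|\leq r^{-2}$, then on $\{x:B_h(x,r)\Subset U\}$ there is a Ricci flow $h(t)$, $t\in[0,r^2/A]$, with $h(0)=h$ and $|\Rm(h(t))|\leq Ar^{-2}$.
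\end{lma}

We also use the theory of Cheeger-Colding, in its local form on relatively compact balls. The following is the canonical Reifenberg Theorem of Cheeger-Jiang-Naber together with their transformation Theorem \cite[Theorems 7.2 and 7.10]{CJN}.

\begin{thm}\label{thm:CJN}
For $\eta\in(0,1)$ there is $\delta(n,\eta)>0$ with the following property. Suppose $B(p,4)\Subset N$ has $\Ric\geq-\delta$ and is $\delta$-close to $\mathbb B(4)$ in the pointed Gromov-Hausdorff sense. Then there is a harmonic map $u:B(p,1)\to\R^n$ with $u(p)=0$, which is a diffeomorphism onto its image, such that
\begin{enumerate}
\item[(a)] $(1-\eta)d(x,y)^{1+\eta}\leq|u(x)-u(y)|\leq(1+\eta)d(x,y)$;
\item[(b)] for each $B(x,r)\subset B(p,1)$ with $r\leq\frac12$ there is $m>0$ such that $J=|\det du|$ satisfies $\fint_{B(x,r)}|J/m-1|\dv\leq\eta$.
\end{enumerate}
\end{thm}

In \cite{CJN} it is shown that $Tu$ is an almost splitting map on $B(x,r)$ for some matrix $T$. Thus $d(Tu)$ is bounded and is almost orthogonal on average, which gives (b) with $m=|\det T|^{-1}$.

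We say that $(N,p)$ is \textit{$\delta$-Euclidean at scale $r$} if $B(p,8r)\Subset N$, $\Ric\geq-\delta r^{-2}$ on this ball, and $\Vol(B(p,8r))\geq(1-\delta)\omega_n(8r)^n$. By \cite{Colding,CC2}, Theorem~\ref{thm:CJN} applies to $(N,p)$ if it is $\delta$-Euclidean at scale $1$ with $\delta$ small in terms of $n$ and $\eta$.

\section{Almost parallel frames}

This section concerns a single metric. We view a coframe $\theta=(\theta^1,\dots,\theta^n)$ as an $\R^n$-valued $1$-form. The $L^1$ norm of curvature was used on two-dimensional slices in \cite{CCT,Cheeger} to exclude singularities of codimension two. Here we use it in a radial gauge, averaging over the center as in \cite{IL}.

\begin{prop}\label{prop:frame}
There is $\delta_0(n)\in(0,\frac1{10})$ such that if $(N,p)$ is $\delta_0$-Euclidean at scale $1$, then $B(p,\frac13)$ carries a smooth orthonormal coframe $\theta$ and a smooth map $w$ to $\R^n$ with
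\begin{equation}\label{eqn:frame}
\int_{B(p,1/3)}\big(|\nabla\theta|+|dw-\theta|\big)\dv\leq C\int_{B(p,1)}|\Rm|\dv.
\end{equation}
\end{prop}
\begin{proof}
Let $u$ be given by Theorem~\ref{thm:CJN}, with $\eta\leq\frac1{100n}$ to be fixed in Step 1 in terms of $n$. This determines $\delta_0$. By (a) and invariance of domain, $u(B(x,r))$ contains the ball of radius $(1-\eta)r^{1+\eta}$ about $u(x)$ whenever $B(x,r)\Subset B(p,1)$. In particular $V=\mathbb B(\frac12)$ lies in the image of $u$, and
\[
B(p,\tfrac13)\subset u^{-1}(V)\subset B(p,\tfrac35).
\]

\textbf{Step 1.} We claim that
\begin{equation}\label{eqn:weight}
\int_{B(p,3/5)}J^{-2n}\dv\leq C.
\end{equation}
The argument is of John-Nirenberg type, and its constants do not depend on $\eta$. For $x\in B(p,\frac34)$ and $r\leq\frac1{20}$, the average of $J$ over $B(x,r)$ is
\[
J_{x,r}=\frac{|u(B(x,r))|}{\Vol(B(x,r))}\geq c_1r^{n\eta}\geq c_1r.
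\]
Put $E(\lambda,s)=\{x\in B(p,s):J(x)<\lambda\}$, where $\lambda\leq\lambda_0:=c_1/10$ and $s\leq\frac34$. By continuity, each $x\in E(\lambda/4,s)$ has a radius $r_x\leq\lambda/(2c_1)$ with $J_{x,r_x}=\lambda/2$. Among the balls $B(x,r_x)$, choose disjoint balls $B_j$ such that the $5B_j$ cover $E(\lambda/4,s)$.

Let $m_j$ be the number in (b) for $5B_j$. Volume doubling gives $|\lambda/(2m_j)-1|\leq C\eta$. For small $\eta$, Chebyshev's inequality then yields
\[
\Vol\big(5B_j\cap\{J<\lambda/4\}\big)\leq C\eta\Vol(B_j),\qquad
\Vol\big(B_j\cap\{J<\lambda\}\big)\geq\tfrac12\Vol(B_j).
\]
Summing over $j$,
\[
\Vol\big(E(\lambda/4,s)\big)\leq C_1\eta\Vol\big(E(\lambda,s+\lambda/(2c_1))\big).
\]
We iterate this over the levels $4^{-j}\lambda_0$. The radius increases by at most $\frac1{15}$ in total, so $\Vol(E(4^{-j}\lambda_0,\frac35))\leq C(C_1\eta)^j$. Fixing $\eta$ with $C_1\eta\leq\frac12\,4^{-2n}$ proves \eqref{eqn:weight}.

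\textbf{Step 2.} We use $z=u$ as coordinates on $u^{-1}(V)$, so that $dz=J\dv$. For a continuous bounded function $f\geq0$ on $V$ and $y\in V$, let
\[
H_yf(z)=\int_0^1|z-y|\,f(y+t(z-y))\,dt.
\]
We claim that there is $y\in V$ with
\begin{equation}\label{eqn:average}
\int_V(H_yf)\,J^{-1}\,dz\leq C\int_Vf\,dz.
\end{equation}
Substitute $\xi=z+s(y-z)$ with $s=1-t$. Since $V$ has diameter $1$,
\[
\int_VH_yf(z)\,dy\leq\int_Vf(\xi)|\xi-z|\int_{|\xi-z|}^1\frac{ds}{s^{n+1}}\,d\xi\leq\int_V\frac{f(\xi)}{|\xi-z|^{n-1}}\,d\xi.
\]
By \eqref{eqn:weight} and $J\leq2^n$, the function $J^{-1}$ is bounded in $L^{2n}(V,dz)$. H\"older's inequality gives $\int_VJ^{-1}|\xi-z|^{1-n}dz\leq C$ for every $\xi$. So \eqref{eqn:average} holds on average over $y$.

\textbf{Step 3.} Let $|\cdot|_e$ be the Euclidean norm of a form in the coordinates $z$. The singular values of $du$ are at most $2$ and their product is $J$. Hence any $1$-form or $2$-form $\zeta$ satisfies
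\begin{equation}\label{eqn:norms}
|\zeta|_g\leq C|\zeta|_e,\qquad|\zeta|_e\leq CJ^{-1}|\zeta|_g.
\end{equation}
Let $F$ be the matrix of curvature $2$-forms in a $g$-orthonormal frame. The function $|F|_e$ does not depend on the frame, and \eqref{eqn:norms} gives
\[
\int_V|F|_e\,dz\leq C\int_{B(p,1)}|\Rm|\dv=:C\mathcal E.
\]
Choose $y$ as in \eqref{eqn:average} for $f=|F|_e$. Let $\theta$ be an orthonormal coframe which is parallel along the straight segments from $y$. Its connection matrix $\omega$ vanishes in the radial direction, so
\[
\omega_z(X)=\int_0^1t\,F_{y+t(z-y)}(z-y,X)\,dt.
\]
Thus $|\omega|_e\leq CH_y|F|_e$ and $\int_V|\omega|_eJ^{-1}dz\leq C\mathcal E$. Since $d\theta=-\omega\wedge\theta$ and $|\theta|_e\leq CJ^{-1}$, we obtain
\[
\int_{u^{-1}(V)}|\nabla\theta|\dv+\int_V|d\theta|_e\,dz\leq C\int_V|\omega|_eJ^{-1}dz\leq C\mathcal E.
\]
Now choose $y'$ as in \eqref{eqn:average} for $f=|d\theta|_e$, and let $w(z)$ be the integral of $\theta$ over the segment from $y'$ to $z$. The homotopy formula gives $|dw-\theta|_e\leq CH_{y'}|d\theta|_e$. By \eqref{eqn:norms} and \eqref{eqn:average}, $\int_{u^{-1}(V)}|dw-\theta|\dv\leq C\mathcal E$.
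\end{proof}

As a consequence, a ball which is Euclidean up to the fixed error $\delta_0$ is Euclidean up to an arbitrarily small error, once its curvature is small in $L^1$.

\begin{prop}\label{prop:improve}
For $\eta>0$ there is $\e(n,\eta)>0$ with the following property. Suppose $(N,p)$ is $\delta_0$-Euclidean at scale $1$, $\Ric\geq-\e$ on $B(p,8)$, and $\int_{B(p,1)}|\Rm|\dv\leq\e$. Then there is $u_0:B(p,\frac1{32})\to\R^n$, a diffeomorphism onto its image, with
\[
u_0(p)=0,\qquad|du_0|\leq1+\eta,\qquad|u_0|\geq d(p,\cdot)-\eta.
\]
\end{prop}
\begin{proof}
By Theorem~\ref{thm:CJN} at scale $\frac1{32}$, it is enough to prove that $B(p_i,\frac18)$ converges to $\mathbb B(\frac18)$ for any sequence $(N_i,p_i)$ as above with $\e_i\to0$.

Let $\theta,w$ be given by Proposition~\ref{prop:frame}, and put $h=|\nabla\theta|+|dw-\theta|$. Along a minimizing geodesic $\gamma$ between $x,y\in B(p_i,\frac18)$, the unit vector $\theta(\gamma')$ varies by at most $\int_\gamma h$. Also $w(y)-w(x)$ differs from $\int_\gamma\theta$ by at most $\int_\gamma h$. The segment inequality \cite[Theorem 2.11]{CC1} therefore gives
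\begin{equation}\label{eqn:segment}
\iint_{B(p_i,1/8)^2}\big|\,|w(x)-w(y)|-d(x,y)\big|\dv_x\dv_y\leq C\e_i.
\end{equation}
Pass to a subsequence such that the closed balls of radius $\frac23$ converge to a compact space $(X,p_\infty)$, and put $B=B(p_\infty,\frac18)$. The maps $u$ from the previous proof converge to a bi-H\"older embedding of $X$ whose image contains $V$. Hence $B$ is homeomorphic to an open subset of $\R^n$.

Take finitely many points of $B$, and approximate them by points of $N_i$. Balls of a fixed small radius about the latter have volume bounded below independently of $i$. By \eqref{eqn:segment} we can choose one point in each ball so that $w$ distorts their mutual distances by $o(1)$. Letting $i\to\infty$ and then shrinking the radius, we see that every finite subset of $B$ embeds isometrically in $\R^n$. A diagonal argument gives an isometric embedding $B\to\mathbb B(\frac18)$ sending $p_\infty$ to $0$. Its image is open by invariance of domain. It is relatively closed because the closed balls about $p_\infty$ are compact. So $B$ is isometric to $\mathbb B(\frac18)$.
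\end{proof}

\section{A-priori local estimates}

\subsection{Ricci flow from an almost Euclidean ball}

We will have non-collapsing only at scale $L\sim\a^{-1/2}$, and we need to improve a curvature bound of size $\a\sim L^{-2}$. So the dependence on $L$ in the next Proposition is essential. The heat flow coupled with the Ricci flow preserves Lipschitz bounds, a fact used by Lee-Tam \cite{LeeTam} in scalar curvature rigidity. We combine it with a comparison of volumes.

\begin{prop}\label{prop:pseudo}
For $K\geq1$ there are $c,C>0$, depending only on $n$ and $K$, with the following property. Let $L\geq C$, and let $g(t)$ be a Ricci flow on $N\times[0,1]$ with $B_0(p,L)\Subset N$. Suppose that
\begin{enumerate}
\item[(i)] $|\Rm(g(t))|\leq t^{-1}$, $\mathcal R(g(t))\geq-e^{-L}$ and $\Ric(g(0))\geq-e^{-L}$;
\item[(ii)] $d_1(p,\cdot)\leq K(d_0(p,\cdot)+1)$ on $B_0(p,L)$, and $\mathrm{inj}_{g(1)}(p)\geq1$;
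\item[(iii)] there is $u_0:B_0(p,L)\to\R^n$, a diffeomorphism onto its image, with $u_0(p)=0$, $|du_0|_{g(0)}\leq1+e^{-L}$ and $|u_0|\geq d_0(p,\cdot)-e^{-L}$.
\end{enumerate}
Then $|\Rm|(p,1)\leq Ce^{-cL}$.
\end{prop}
\begin{proof}
In this proof constants may depend on $K$, and $L$ is large. Put $\rho=d_t(p,\cdot)+\b\sqrt t$ and $\ell=L/(20K)$. By Lemma~\ref{lma:RF}(a), $\rho(x,s)\leq\rho(x,t)$ if $s\leq t$ and $\rho(x,t)<L$. Thus $\{\rho\leq L/2\}$ is a compact subset of $B_0(p,2L/3)\times[0,1]$, and (ii) gives
\begin{equation}\label{eqn:region}
B_0(p,2\ell)\times[0,1]\subset\{\rho\leq L/6\}.
\end{equation}
Choose a smooth domain $\Omega$ with $B_0(p,3L/4)\subset\Omega\Subset B_0(p,L)$. Let $u$ solve $\Box u=0$ on $\Omega\times[0,1]$ with zero boundary values. As initial value we take $u_0$ times a cut-off function which is $1$ on $B_0(p,2L/3)$. Then $u$ is smooth and $|u|\leq2L$.

\textbf{Step 1.} We estimate $du$. For a unit vector $b\in\R^n$, the function $v=b\cdot u$ satisfies
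\[
\Box v^2=-2|\nabla v|^2,\qquad\Box|\nabla v|^2=-2|\nabla^2v|^2.
\]
Let $\phi$ be a non-increasing cut-off function of $\rho$, equal to $1$ for $\rho\leq L/2-1$ and to $0$ for $\rho\geq L/2$. By Lemma~\ref{lma:RF}(b), $|\nabla\phi|\leq C$ and $\Box\phi^2\leq C$ in the barrier sense. Hence $\Box(\phi^2|\nabla v|^2+Cv^2)\leq0$ for a suitable $C$, and the maximum principle gives $|\nabla v|^2\leq CL^2$ on $\{\rho\leq L/3\}$.

Next let $\chi$ be smooth, positive and non-decreasing, constant on $[0,\b+2]$ and equal to $e^s$ for $s\geq\b+3$. Then $\psi=e^{Ct}\chi(\rho)$ satisfies $\Box\psi\geq0$ for a suitable $C$. The maximum principle on $\{\rho\leq L/3\}$ gives
\[
|\nabla v|^2\leq(1+e^{-L})^2+CL^2e^{-L/3}\psi.
\]
By \eqref{eqn:region}, it follows that $|du|\leq\lambda:=1+e^{-L/10}$ on $B_0(p,2\ell)\times[0,1]$.

Put $B=B_0(p,\ell)$ and $\bar u=u/\lambda$, so that $|d\bar u|\leq1$. For $x\in B$, Lemma~\ref{lma:RF}(a) gives $B_{t/2}(x,\sqrt t)\Subset B_0(p,2\ell)$. Shi's estimates and the interior Bernstein estimates for the heat equation then give
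\begin{equation}\label{eqn:higher}
|\nabla^j\Rm|\leq C_jt^{-1-j/2},\qquad|\nabla^{j+1}\bar u|\leq C_jt^{-j/2}\quad\text{on }B\times(0,1].
\end{equation}
In particular $|\partial_t\bar u|\leq Ct^{-1/2}$, so $|\bar u-u_0|\leq C$ on $B\times[0,1]$. Orient $B$ by $u_0$. By (iii), $|\bar u|>\ell/2$ near $\partial B$, and $\bar u(t)$ has degree one over $\mathbb B(\ell/2)$. Writing $J=\det d\bar u$ with respect to $g(t)$, we have
\begin{equation}\label{eqn:degree}
\int_Bf(\bar u)J\dv_{g(t)}=\int_{\R^n}f\,dz\quad\text{for all }f\in C_c^\infty(\mathbb B(\ell/2)).
\end{equation}

\textbf{Step 2.} We compare volumes. Let $Q^{ij}=\langle\nabla\bar u^i,\nabla\bar u^j\rangle$. The eigenvalues of $Q$ are at most $1$ and their product is $J^2$, so they lie in $[J^2,1]$. Therefore
\begin{equation}\label{eqn:Q}
|Q-I|+|Q-JI|\leq C(1-J).
\end{equation}
Let $\varphi\in C_c^\infty(\mathbb B(\ell/2))$ be $e^{-\sqrt{1+|z|^2}}$ times a radially non-increasing cut-off function which is $1$ on $\mathbb B(\ell/2-1)$. Then $|D\varphi|\leq C$ and $|D^2\varphi|\leq C\varphi+Ce^{-\ell/2}$. By \eqref{eqn:degree},
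\[
\mathcal D(t):=\int_B\varphi(\bar u)(1-J)\dv_{g(t)}=\int_B\varphi(\bar u)\dv_{g(t)}-\int_{\R^n}\varphi\,dz.
\]
We differentiate the last expression and integrate by parts. Applying \eqref{eqn:degree} to $f=\Delta\varphi$, whose integral vanishes, we get
\[
\mathcal D'(t)=-\int_B\varphi_{ij}(\bar u)\big(Q^{ij}-J\delta^{ij}\big)\dv_{g(t)}-\int_B\mathcal R\,\varphi(\bar u)\dv_{g(t)}.
\]
By (i) and volume comparison for $g(0)$, $\Vol_t(B)\leq CL^n$. So \eqref{eqn:Q} gives
\[
\mathcal D'\leq C\mathcal D+CL^ne^{-\ell/2}.
\]
At $t=0$ we have $|\bar u|\geq d_0(p,\cdot)-CLe^{-L/10}$. Regard $\varphi$ as a non-increasing function of the radius. Volume comparison gives
\[
\int_B\varphi(d_0(p,\cdot))\dv_{g(0)}\leq(1+CL^2e^{-L})\int_{\R^n}\varphi\,dz,
\]
so $\mathcal D(0)\leq CL^{n+2}e^{-L/10}$. By Gronwall's inequality, $\mathcal D(1)\leq Ce^{-cL}$.

\textbf{Step 3.} On $B_1(p,1)\subset B_0(p,1+\b)$ we have $|\bar u|\leq C$, hence $\varphi(\bar u)\geq c$. By \eqref{eqn:Q},
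\[
\int_{B_1(p,1)}|Q-I|\dv_{g(1)}\leq Ce^{-cL}.
\]
By (ii) and \eqref{eqn:higher}, both $g(1)$ and $Q$ are bounded in $C^3$ in normal coordinates on $B_1(p,\frac12)$. Interpolation gives $|Q-I|+|\nabla Q|+|\nabla^2Q|\leq Ce^{-cL}$ at $(p,1)$, with a smaller $c$. Thus $\bar u(1)$ is a coordinate system near $p$, in which $Q$ is the inverse matrix of $g(1)$. The coordinate formula for the curvature and \eqref{eqn:higher} finish the proof.
\end{proof}

\subsection{Lifting a collapsed flow}

In this subsection $\a$ is smaller than a dimensional constant and $a=\a^{-1/2}$. We assume that $B_{g_0}(x_0,3a)\Subset M$, and that $g(t)$, $t\in[0,1]$, is a Ricci flow on this ball with $g(0)=g_0$ and
\begin{equation}\label{eqn:standing}
|\Rm(g(t))|\leq\a t^{-1},\qquad\mathcal R(g(t))\geq-\delta_0\a,\qquad\Ric(g_0)\geq-\delta_0\a.
\end{equation}
For $x\in B_0(x_0,a+8)$ and $t\in(0,1]$, let $N_{x,t}=\{v\in T_xM:|v|<a\sqrt t\}$, where $|v|$ is the norm of $g(t)$. Let $\pi_{x,t}$ be the exponential map of $g(t)$ on $N_{x,t}$. It is well defined by Lemma~\ref{lma:RF}(a). By Rauch's Theorem it is a local diffeomorphism, and $\pi_{x,t}^*g(t)$ is within a factor $2$ of the Euclidean metric. By the Gauss Lemma, $|v|$ is the distance from $0$ for $\pi_{x,t}^*g(t)$.

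Since $\Ric(g(t))$ has no good lower bound, distances may expand. We first show that balls of the lifted initial metric stay away from the boundary. The packing argument below is a familiar one in the non-collapsed case, see for example \cite{TW}.

\begin{lma}\label{lma:lift}
There is $K(n)\geq2$ such that if $K(r+1)<a$, then every path from $x_0$ of $g_0$-length at most $r$ lifts through $\pi_{x_0,1}$, starting from $0$, to a path in $\{|v|\leq K(r+1)\}$.
\end{lma}
\begin{proof}
We choose $K$ below and then require $a\geq10K$. Call $(x,t)$ \textit{good} if every path from $x$ of $g_0$-length at most $\sqrt t$ lifts through $\pi_{x,t}$, starting from $0$, to $\{|v|\leq K\sqrt t\}$. We will use the following fact.

\smallskip
$(*)$ Let $(y,s)$ be good, where $s=t$ or $s=t/4$. Let $y=\pi_{x,t}(v)$ with $|v|+K\sqrt t<a\sqrt t$. Then every path from $y$ of $g_0$-length at most $\sqrt s$ lifts through $\pi_{x,t}$, starting from $v$, to $\{|\cdot|\leq|v|+K\sqrt t\}$.
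\smallskip

Indeed, $g(t)\leq4g(t/4)$ for small $\a$. So $\pi_{y,s}$ maps the radii of the closed ball of radius $K\sqrt s$ to paths of $g(t)$-length at most $K\sqrt t$. Lifting these paths from $v$ defines a continuous map $\Phi$ on that ball with $\pi_{x,t}\circ\Phi=\pi_{y,s}$ and $|\Phi|\leq|v|+K\sqrt t$. Composing $\Phi$ with the lift of the given path to $N_{y,s}$ proves $(*)$.

Let $t_j=4^{-j}$ and $R_j=a+8(1-2^{-j})$. We show by downward induction that $(x,t_j)$ is good for all $x\in B_0(x_0,R_j)$. For large $j$ this holds because $g(t_j)\leq4g_0$ on the compact set concerned. Assume it for $j+1$ and let $x\in B_0(x_0,R_j)$. Rescale so that $t_j=1$, and use a tilde for the flow pulled back to $N_{x,1}$.

A path from $x$ of $g_0$-length at most $4$ consists of eight pieces to which $(*)$ applies. Hence $\tilde B_0(0,4)\subset\{|v|\leq8K\}\Subset N_{x,1}$. Suppose the lift of a path of $g_0$-length at most $1$ reaches $\{|v|=2m\}$, where $m\in\mathbb N$. It passes through points $v_i$ with $|v_i|=2i$ for $0\leq i\leq m$. The balls $\tilde B_1(v_i,1)$ are disjoint and have $\tilde g(1)$-volume at least $c$. By Lemma~\ref{lma:RF}(a) they lie in $\tilde B_0(0,3)$. Using \eqref{eqn:standing} and volume comparison at time zero,
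\[
c(m+1)\leq\Vol_1\big(\tilde B_0(0,3)\big)\leq e\Vol_0\big(\tilde B_0(0,3)\big)\leq C.
\]
These constants do not depend on $K$. So $K=2C/c+2$ closes the induction.

Finally, cut a path of length at most $r$ into at most $r+1$ pieces of length at most $1$, and apply $(*)$ with $s=t=1$.
\end{proof}

From now on let $N=N_{x_0,1}$, $\pi=\pi_{x_0,1}$ and $\tilde g(t)=\pi^*g(t)$. Part (b) of the next Lemma is a version of the covering Lemma of Kapovitch-Wilking \cite[Lemma 1.6]{KW}.

\begin{lma}\label{lma:cover}
There is $\sigma(n)\in(0,1)$ such that, with $r_0=\sigma a$,
\begin{enumerate}
\item[(a)] $(N,\tilde g(0),0)$ is $\delta_0$-Euclidean at scale $r_0$;
\item[(b)] $\int_{\tilde B_0(0,r_0)}|\Rm(\tilde g(0))|\dv_{\tilde g(0)}\leq Cr_0^{n-2}k(x_0,r_0)$.
\end{enumerate}
\end{lma}
\begin{proof}
If $16K\sigma\leq1$, then $\tilde B_0(0,8r_0)\Subset N$ by Lemma~\ref{lma:lift}. This ball contains $\tilde B_1(0,8r_0-1)$ by Lemma~\ref{lma:RF}(a). The scalar curvature bound and Rauch's Theorem for $g(1)$ give
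\[
\Vol_0\big(\tilde B_0(0,8r_0)\big)\geq e^{-\delta_0\a}(1-64n\sigma^2)\,\omega_n(8r_0-1)^n.
\]
Part (a) follows by taking first $\sigma$ and then $\a$ small.

For (b), let $m_r(y)$ be the number of preimages of $y$ in $\tilde B_0(0,r)$. Any $y,z\in B_0(x_0,r_0)$ are joined by a path of length less than $2r_0$. Lifting it from each preimage of $y$ shows that $m_{r_0}(y)\leq m_{3r_0}(z)$. Integrating in $z$, we get
\[
m_{r_0}(y)\Vol_0(B_0(x_0,r_0))\leq\Vol_0(\tilde B_0(0,3r_0))\leq Cr_0^n.
\]
Multiplying by $|\Rm(g_0)|(y)$ and integrating in $y$ gives (b).
\end{proof}

Together these results show that a small bound $\a t^{-1}$ improves itself.

\begin{prop}\label{prop:self}
For $\Gamma\geq1$ there is $\a_0(n,\Gamma)>0$ such that for each $\a\leq\a_0$ there are $\e(n,\a)>0$ and $\Lambda_2(n,\a)\geq3\a^{-1/2}$ with the following property. Let $g(t)$, $t\in[0,1]$, be a Ricci flow on $B_{g_0}(x_0,\Lambda_2)\Subset M$ with $g(0)=g_0$ and
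\[
|\Rm(g(t))|\leq\a t^{-1},\qquad\Ric(g_0)\geq-\e,\qquad k(x_0,\sigma\a^{-1/2})\leq\e.
\]
Then \eqref{eqn:standing} holds on $B_{g_0}(x_0,3\a^{-1/2})$, and $|\Rm|(x_0,1)\leq\a/\Gamma$.
\end{prop}
\begin{proof}
Put $L=r_0/32$ and $\eta=\min\{\delta_0\a,e^{-L}\}$. Take $\Lambda_2=3a+\Lambda_1(n,\eta)+1$ and $\e$ small. Then Lemma~\ref{lma:RF}(c) gives $\mathcal R(g(t))\geq-\eta$ on $B_0(x_0,3a)$, and we may assume $\Ric(g_0)\geq-\eta$. So \eqref{eqn:standing} holds, and the lifted flow satisfies (i) of Proposition~\ref{prop:pseudo} with $p=0$. Condition (ii) follows from Lemma~\ref{lma:lift} and the definition of $N$. By Lemma~\ref{lma:cover}, we may apply Proposition~\ref{prop:improve} at scale $r_0$. If $\e$ is small in terms of $n$ and $\a$, it provides the map in (iii). Hence
\[
|\Rm|(x_0,1)\leq Ce^{-c/\sqrt\a},
\]
where $c$ and $C$ depend only on $n$. This is at most $\a/\Gamma$ when $\a\leq\a_0(n,\Gamma)$.
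\end{proof}

\section{Existence of Ricci flow and the gap Theorem}

\subsection{Construction of the flow}

From now on $\Gamma=2A$, with $A$ from Lemma~\ref{lma:Hochard}, and $\a_0=\a_0(n,\Gamma)\leq1$.

\begin{prop}\label{prop:exist}
For $\a\leq\a_0$ there are $\e(n,\a)>0$ and $\Lambda(n,\a)\geq\Lambda_2$ with the following property. Suppose $(M,g_0)$ is complete, $\Ric(g_0)\geq-\e$, and $k(x,r)\leq\e$ for all $x\in M$ and $r\leq\Lambda$. Then on every ball $B_{g_0}(x_0,R)$ there is a Ricci flow $g(t)$, $t\in[0,1]$, with $g(0)=g_0$ and $|\Rm(g(t))|\leq\a t^{-1}$.
\end{prop}
\begin{proof}
Take $\e$ from Proposition~\ref{prop:self}, and put $\Lambda=\Lambda_2+\sqrt{2A/\a}+\b+2$ and $R_0=R+3\Lambda$. By Lemma~\ref{lma:Hochard}, there is a flow with $|\Rm|\leq\a t^{-1}$ on $B_0(x_0,R_0)\times[0,t_0]$ for some $t_0=2^{-m}$. Let $t_{j+1}=2t_j$ and $R_{j+1}=R_j-\Lambda\sqrt{t_j}$.

Suppose such a flow exists on $B_0(x_0,R_j)\times[0,t_j]$, where $t_j\leq\frac12$. We rescale by $t_j$ and apply Proposition~\ref{prop:self} at each point of $U=B_0(x_0,R_j-(\Lambda_2+1)\sqrt{t_j})$. This gives
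\[
|\Rm(g(t_j))|\leq r^{-2}\quad\text{on }U,\qquad r^2:=2At_j/\a.
\]
By Lemma~\ref{lma:RF}(a), $B_{t_j}(x,r)\Subset U$ for $x\in B_0(x_0,R_{j+1})$. So Lemma~\ref{lma:Hochard} continues the flow on $B_0(x_0,R_{j+1})$ for a further time $r^2/A\geq t_j$. On $[t_j,t_{j+1}]$ we have
\[
|\Rm|\leq Ar^{-2}=\frac\a{2t_j}\leq\frac\a t.
\]
The joined flow is smooth, since its time derivatives at $t_j$ are determined by $g(t_j)$. After $m$ steps we reach $t_m=1$. As $\sum_{j<m}\sqrt{t_j}<3$, we have $R_m\geq R$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:almost-flat}]
Rescale so that $D=1$, and let $\a\leq\a_0$. For $r\geq1$ we have $k(x,r)=r^2k(x,1)$. So if $\e_1$ is small in terms of $n$ and $\a$, Proposition~\ref{prop:exist} gives a flow on $M\times[0,1]$ with $|\Rm|\leq\a t^{-1}$. It satisfies \eqref{eqn:standing} by Proposition~\ref{prop:self}. Lemma~\ref{lma:lift} with $r=1$ gives $\mathrm{diam}(M,g(1))\leq4K$. Thus
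\[
|\Rm(g(1))|\cdot\mathrm{diam}(M,g(1))^2\leq16K^2\a,
\]
and the Gromov-Ruh Theorem \cite{Gromov,Ruh} applies once $\a=\a(n)$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1.} We show that $\nu:=\AVR(\widetilde M)\geq1-\delta_0$. Fix $\a=\a_0$ and let $\e_0$ be small. For every $T>0$, Proposition~\ref{prop:exist} applies to $T^{-1}g_0$, and the resulting flow satisfies \eqref{eqn:standing} by Proposition~\ref{prop:self}. Lemma~\ref{lma:cover}(a) then gives a local isometry $\pi_T:(N_T,p_T)\to(M,g_0,x_0)$ such that $(N_T,p_T)$ is $\delta_0$-Euclidean at scale $r_0\sqrt T$. By volume comparison,
\[
\Vol(B(p_T,r))\geq(1-\delta_0)\omega_nr^n\quad\text{for }r\leq8r_0\sqrt T.
\]
On a ball of fixed radius about $p_T$, the metric is pulled back from a fixed compact subset of $M$. So its curvature and all derivatives of curvature are bounded independently of $T$, and its injectivity radius is bounded below by \cite{CGT}. Along a sequence $T\to+\infty$, the manifolds $(N_T,p_T)$ converge smoothly to a complete manifold $N_\infty$ with $\AVR(N_\infty)\geq1-\delta_0$, and the maps $\pi_T$ converge to a local isometry $N_\infty\to M$. This is a covering map. Hence $\widetilde M$ covers $N_\infty$, and $\nu\geq1-\delta_0$.

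\textbf{Step 2.} Let $\kappa=\liminf_{r\to\infty}k(x_0,r)\leq\e_0$, and choose $r_i\to+\infty$ with $k(x_0,r_i)\to\kappa$. We work on $\widetilde M$ with the lift $g$ of $r_i^{-2}g_0$, and we suppress the index $i$. Let $p$ be a lift of $x_0$ and $d=d(p,\cdot)$. By Step 1, $(\widetilde M,g,p)$ is $\delta_0$-Euclidean at scale $1$. The proof of Lemma~\ref{lma:cover}(b) gives $\int_{B(p,1)}|\Rm|\dv\leq C\kappa+o(1)$. So Proposition~\ref{prop:frame} provides an orthonormal coframe with
\[
\int_{B(p,1/3)}|\nabla\theta|\dv\leq C\kappa+o(1).
\]
The volume ratio of $B(p,r)$ tends to $\nu$ for each $r>0$. By the almost volume cone estimates of Cheeger-Colding \cite[Section 4]{CC1}, there are smooth approximations $f$ of $d^2/2$ with $\Delta f=n$ such that
\[
\sup_{B(p,1/3)}|\nabla f|\leq C,\qquad\int_{B(p,1/3)}\big(|\nabla^2f-g|+\big||\nabla f|-d\big|\big)\dv=o(1).
\]
Define $Y=\theta(\nabla f):B(p,\frac13)\to\R^n$. Then $|Y|=|\nabla f|$, and
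\[
h:=|dY-\theta|\leq C|\nabla^2f-g|+C|\nabla\theta|.
\]
Therefore
\begin{equation}\label{eqn:tau}
\tau:=\int_{B(p,1/3)}\big(h+\big||Y|-d\big|\big)\dv\leq C\kappa+o(1).
\end{equation}

\textbf{Step 3.} We replace $Y$ by a Lipschitz truncation, as in \cite{AF}. Let $s=\frac1{100}$, and let $G$ be the set of $x\in B(p,s)$ such that $\fint_{B(x,r)}h\dv\leq1$ for all $r\leq\frac14$. The maximal inequality gives $\Vol(B(p,s)\setminus G)\leq C\tau$. Telescoping the $L^1$ Poincar\'e inequality shows that $Y|_G$ is $C$-Lipschitz. Extend it to a $C$-Lipschitz map $Z:B(p,s)\to\R^n$. Since $dZ=dY$ almost everywhere on $G$,
\begin{equation}\label{eqn:Z}
\int_{B(p,s)}\big(|dZ-\theta|+\big||Z|-d\big|\big)\dv\leq C\tau.
\end{equation}
The function $|Z|-d$ is $C$-Lipschitz and the manifold is non-collapsed. So \eqref{eqn:Z} implies $\sup\big||Z|-d\big|\leq C\tau^{1/(n+1)}$, which is less than $s/4$ if $\e_0$ is small and $i$ is large.

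Orient the ball by $\theta$. Then $Z$ has a well defined degree $m\in\mathbb Z$ over $\mathbb B(s/2)$. Fix a radial function $\varphi\in C_c^\infty(\mathbb B(s/2))$ with integral $1$. Since $dZ$ is bounded, $|\det dZ-1|\leq C|dZ-\theta|$. Thus \eqref{eqn:Z} gives
\[
m=\int_{B(p,s)}\varphi(Z)\det dZ\dv=\int_{B(p,s)}\varphi(d)\dv+O(\tau).
\]
The last integral tends to $\nu$ as $i\to\infty$. By \eqref{eqn:tau}, $|m-\nu|\leq C\kappa+o(1)$. If $\e_0$ is small this forces $m=1$, because $\frac9{10}\leq\nu\leq1$. This proves \eqref{eqn:main}.

In particular $\nu\geq1-C\e_0$, so $\widetilde M$ is diffeomorphic to $\R^n$ for small $\e_0$ by \cite[Theorem A.1.11]{CC2}. If $\kappa=0$, then $\nu=1$, and $\widetilde M$ is isometric to $\R^n$ by the rigidity in the volume comparison.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dini}]
Volume comparison gives $k(x,r)\leq C\int_r^{2r}k(x,s)\,s^{-1}ds$. So \eqref{eqn:dini} implies that $k\leq C\e$ everywhere and that $k(x,r)\to0$ as $r\to+\infty$. Now apply Theorem~\ref{thm:main}.
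\end{proof}

\begin{rem}\label{rem:sharp}
The following examples, multiplied by Euclidean factors, show in what sense Theorem~\ref{thm:main} is sharp.
\begin{enumerate}
\item A convex surface obtained by rounding off a cone of angle $2\pi(1-\tau)$, with $\tau$ small, has $k\leq C\tau$ and $1-\AVR=\tau$. So (ii) alone does not imply flatness, and the linear order in \eqref{eqn:main} cannot be improved.
\item The Eguchi-Hanson and Taub-NUT metrics are simply connected, Ricci flat and non-flat. For both, $k$ is bounded and $k(x_0,r)\to0$. The second does not have Euclidean volume growth. So for $n\geq4$, the constant in (ii) must be small.
\item Let $0<p<1$ and $0<\tau<1-p$. The metric $ds^2+s^2(1+s^2)^{-\tau}d\vartheta^2$ on $\R^2$ has Gauss curvature in $(0,3\tau(1+s^2)^{-1}]$. Hence
\[
r^2\Big(\fint_{B(x,r)}|\Rm|^p\dv\Big)^{1/p}\leq C(p)\,\tau
\]
on all balls, while $\AVR=0$. So Theorem~\ref{thm:main} fails for $L^p$ averages with $p<1$.
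\end{enumerate}
\end{rem}

\end{document}
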